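\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmM}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\teich}{\mathrm{Teich}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{On the failure of quasiconformal rigidity for entire functions of finite type}
\author{Claude}
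\date{Autonomous unpublished manuscript}
\keywords{Complex dynamics; quasiconformal rigidity; Speiser class; Teichm\"uller theory}

\begin{document}

\begin{abstract}
We construct a nontrivial continuum of entire functions with three singular values which are all topologically conjugate, and no two of which are quasiconformally conjugate. Their Julia set is the plane and their dynamical Teichm\"uller spaces are points. The construction combines quasiconformal folding with a twist that is handed back and forth between two critical orbits.
\end{abstract}

\maketitle

\section{Notations}

\begin{itemize}
\item $D(x,\rho)$ is the open disk of center $x$ and radius $\rho$, and $\D=D(0,1)$.
\item An entire function is of \emph{finite type} if it has finitely many singular values, that is, critical values and finite asymptotic values.
\item $\diam$ is the Euclidean diameter, and $\diam_Y$ is the hyperbolic diameter in a domain $Y$.
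\item The oscillation of a real function is $\osc u=\sup u-\inf u$.
\item If $F$ is univalent, $[F](x,x')=(F(x)-F(x'))/(x-x')$, and $[F](x,x)=F'(x)$.
\item A continuum is a nonempty compact connected set. It is \emph{trivial} if it is a point.
\item Quasiconformal maps preserve orientation.
\end{itemize}

\section{Introduction}

The Teichm\"uller space $\teich(f)$ of McMullen and Sullivan \cite{MS98} parametrizes the maps which are quasiconformally conjugate to a holomorphic map $f$. When $f$ is rational, this parametrization is an immersion into moduli space \cite{Ast14}. Whether it reaches the whole \emph{topological} conjugacy class of $f$ is the problem of quasiconformal rigidity:

\smallskip
\emph{If two maps are conjugate by an orientation-preserving homeomorphism, are they conjugate by a quasiconformal one?}
\smallskip

The natural setting for this problem is that of maps with a finite-dimensional parameter space, such as rational maps and entire functions of finite type \cite{EL92}. We refer to \cite{McM95} and \cite{Ben17} for its place among the rigidity conjectures.

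The answer is positive for large classes of real polynomials \cite{KSvS07}, for non-renormalizable polynomials without neutral cycles \cite{KvS09}, and for rational maps with enough expansion \cite{PR99,Hai01}. For entire functions, Rempe \cite{Rem09} proved that the dynamics near infinity is quasiconformally rigid. Rempe-Gillen and van Strien \cite{RvS15} gave a positive answer for all real entire functions of finite type with real singular values, when the conjugacy preserves the real line. Henriksen \cite{Hen03} disproved the stronger \emph{combinatorial} rigidity conjecture for cubic polynomials, but his examples are not topologically conjugate. To our knowledge, no counterexample to the question above was known among maps with finitely many singular values.

We show that for entire functions of finite type the answer is no.

\begin{thmM}
There exist a family $(f_\lambda)$ of transcendental entire functions, parametrized by a polydisk $\Delta\subset\C^3$, and a nontrivial continuum $X\subset\Delta$ with the following properties. The critical values of $f_\lambda$ are the three coordinates of $\lambda$, there are no finite asymptotic values, and for all $\lambda\neq\lambda'$ in $X$:
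\begin{itemize}
\item[$i)$] $f_\lambda$ and $f_{\lambda'}$ are conjugate by an orientation-preserving homeomorphism of $\C$;
\item[$ii)$] $f_\lambda$ and $f_{\lambda'}$ are not quasiconformally conjugate;
\item[$iii)$] the Julia set of $f_\lambda$ is $\C$, and $f_\lambda$ has no nonzero invariant Beltrami differential.
\end{itemize}
\end{thmM}

The functions $f_\lambda$ all lie in one parameter space in the sense of Eremenko and Lyubich \cite{EL92}. Thus we obtain:

\begin{coro}
There is an entire function $f$ with three singular values and empty Fatou set such that $\teich(f)$ is a point, while the topological conjugacy class of $f$ in its parameter space contains a nontrivial continuum of maps, no two of which are affinely conjugate.
\end{coro}

Our functions have critical points of unbounded local degree, and the proof depends on this. The problem for rational maps is not settled here.

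Here is the mechanism. The plane contains tiny spirals $\Sigma_k$ tending to infinity, on which $f_\lambda$ has the form $\lambda_0+\zeta^{m_k}$. The orbit of the critical value $\lambda_{(-1)^k}$ passes through a point $z_k$ of the $k$-th spiral. In the middle of this spiral sits a critical point with that same critical value, and this creates a repelling cycle. When $z_k$ travels along the spiral, the multiplier of the cycle turns many times around the origin. The orbit of $\lambda_0$ spends a long time near the cycle, and the orbit of $z_{k-1}$ follows it. The turning therefore makes $f_\lambda(z_{k-1})$ revolve around $\lambda_0$, which drives $z_{k-1}$ along the whole previous spiral. A motion imposed arbitrarily far away is thus still felt in the first spiral, and $X$ is not a point.

The conjugacies come from a general criterion which involves no quasiconformal estimate.

\begin{defi}
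Let $g$ be an entire function of finite type precomposed with a homeomorphism. A \emph{natural family} over a domain $\Delta\subset\C^N$ is a family of entire functions $f_\lambda=\psi_\lambda\circ g\circ\phi_\lambda^{-1}$, where $\psi_\lambda,\phi_\lambda$ are homeomorphisms of $\C$ depending continuously on $\lambda$.
\begin{itemize}
\item The family is \emph{$(\delta,r)$-contracting} if the following holds. Whenever $Z\subset\Delta\times\C$ is connected and $\{f_\lambda(z):(\lambda,z)\in Z\}$ has diameter at most $2r$, the projection of $Z$ to $\C$ has diameter at most $\delta$.
\item A map $f$ is \emph{$r$-expansive} if every continuum $E$ with $\diam f^j(E)\le r$ for all $j\ge0$ is trivial.
\end{itemize}
\end{defi}

The second notion is Kato's continuum-wise expansivity \cite{Kat93}.

\begin{thmA}
Let $(f_\lambda)$ be a $(\delta,r)$-contracting natural family with $12\delta\le r$, and let $X\subset\Delta$ be a continuum. Assume that for all $\lambda\in X$:
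\begin{itemize}
\item[$i)$] the orbits of the singular values of $f_\lambda$ are infinite and pairwise disjoint;
\item[$ii)$] these orbits lie in a union of disjoint open disks of radius $\delta$, independent of $\lambda$;
\item[$iii)$] $f_\lambda$ is $r$-expansive.
\end{itemize}
Then the maps $f_\lambda$, $\lambda\in X$, are pairwise conjugate by orientation-preserving homeomorphisms.
\end{thmA}

Several ingredients are borrowed. The functions are built with Bishop's folding theorem, and critical points of very high degree already drive his example of a wandering domain \cite{Bis15}. Fixed point arguments are used to prescribe singular orbits in \cite{BL19} and \cite{MS20}. Moving an escaping critical value around a quadratic-like map is a form of the turning deformation \cite{Bra93}, and the proof of Theorem A is a version of the classical pullback argument.

Section \ref{sec:general} contains the proof of Theorem A. The family is built in Section \ref{sec:family}, and the continuum $X$ in Section \ref{sec:continuum}. The Main Theorem is proved in Section \ref{sec:main}.

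\section{Expansive families}\label{sec:general}

\subsection{Generalities}

\begin{lem}\label{lem:dist}
Let $Y,Y'\subsetneq\C$ be simply connected domains.
\begin{itemize}
\item[$a)$] If $F$ is univalent on $Y$ and $x,x'$ are at hyperbolic distance at most $H$, then
$$\big|\log\big([F](x,x')/F'(x)\big)\big|\le C(H)$$
for the branch which vanishes on the diagonal.
\item[$b)$] If $b\notin Y$, then $\log(z-b)$ is Lipschitz from the hyperbolic metric of $Y$ to the Euclidean metric, with an absolute constant.
\item[$c)$] Let $F$ be holomorphic on a product of disks, with $|\re F|\le C$. On a subset whose projections to the factors have hyperbolic diameter at most $H$, the oscillation of $\im F$ is bounded in terms of $C$ and $H$.
\item[$d)$] For each $M$ there is an increasing function $\Phi_M$, with $\Phi_M(0^+)=0$, such that $\diam_YE\le\Phi_M(\diam_{Y'}F(E))$ whenever $F:Y\to Y'$ is holomorphic and proper of degree at most $M$ and $E\subset Y$ is connected.
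\end{itemize}
\end{lem}

Items $a)$ and $b)$ are forms of Koebe's theorems. Item $c)$ is the Schwarz lemma for maps into a strip. Item $d)$ is the standard distortion lemma for Blaschke products of bounded degree, see \cite{CJY94}.

\begin{lem}\label{lem:lift}
Let $(f_\lambda)$ be a natural family and $t\mapsto\lambda(t)$ a continuous map, defined on an interval or a disk containing $0$. Let $H_t$ be an isotopy with $H_0=\id$ and $H_t(\psi_{\lambda(0)}(s))=\psi_{\lambda(t)}(s)$ for every singular value $s$ of $g$. Then there is an isotopy $\tilde H_t$ with $\tilde H_0=\id$ and
$$H_t\circ f_{\lambda(0)}=f_{\lambda(t)}\circ\tilde H_t .$$
Moreover $\tilde H_t(\phi_{\lambda(0)}(o))=\phi_{\lambda(t)}(o)$ whenever $g(o)$ is a singular value.
\end{lem}

\begin{proof}
The isotopy $\psi_{\lambda(t)}^{-1}H_t\psi_{\lambda(0)}$ fixes the set $S$ of singular values of $g$. It lifts through the covering $g:\C\setminus g^{-1}(S)\to\C\setminus S$, and the lift extends to an isotopy $L_t$ of $\C$ fixing $g^{-1}(S)$. Take $\tilde H_t=\phi_{\lambda(t)}L_t\phi_{\lambda(0)}^{-1}$.
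\end{proof}

\subsection{Construction of conjugacies}

\begin{proof}[Proof of Theorem A]
Let $\lambda,\lambda'\in X$, and write $f=f_\lambda$ and $\hat f=f_{\lambda'}$. Taking Hausdorff limits, expansivity gives the following property for $f$, and likewise for $\hat f$:
\begin{itemize}
\item[$(*)$] if $(E_j)$ is a bounded sequence of continua and $\limsup_j\diam f^i(E_j)\le r$ for each $i$, then $\diam E_j\to0$.
\end{itemize}

Fix $j\ge1$. On some connected open neighborhood of $X$, the points of the singular orbits up to time $j$ remain distinct and remain in the disks of $ii)$. Join $\lambda$ to $\lambda'$ by a path $\lambda(t)$ in this neighborhood. The motion of these finitely many points extends to an isotopy $H^0_t$ supported in the disks.

Suppose that $H^i_t$ follows the singular orbits up to time $l\ge0$. By Lemma \ref{lem:lift} it has a lift $H^{i+1}_t$. The points of times $1,\dots,l$ are never singular values, so by uniqueness of path lifting $H^{i+1}_t$ follows the singular orbits up to time $l-1$. This defines $H^0_t,\dots,H^{j+1}_t$. By contraction and induction, all their tracks have diameter at most $2\delta$.

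Put $h_j=H^j_1$ and $\tilde h_j=H^{j+1}_1$. Then
$$h_j\circ f=\hat f\circ\tilde h_j,\qquad |\hat f^i\circ h_j-f^i|=|H_1^{j-i}\circ f^i-f^i|\le2\delta\quad(0\le i\le j).$$
If $I_j$ is a bounded sequence of segments whose lengths tend to $0$, then $(*)$ applies to $h_j(I_j)$ under $\hat f$ and to $h_j^{-1}(I_j)$ under $f$. Hence $(h_j)$ and $(h_j^{-1})$ are locally equicontinuous, and a subsequence of $(h_j)$ converges to a homeomorphism $h$. It preserves orientation because $|h-\id|\le2\delta$.

For $x\in\C$, the path $t\mapsto H^j_1\circ(H^j_t)^{-1}\circ H^{j+1}_t(x)$ joins $h_j(x)$ to $\tilde h_j(x)$. For $i\le j$ its image under $\hat f^i$ is
$$t\mapsto H^{j-i}_1\circ(H^{j-i}_t)^{-1}\circ H^{j+1-i}_t(f^i(x)),$$
which stays within $6\delta$ of $f^i(x)$. By $(*)$, $\tilde h_j(x)-h_j(x)\to0$. Therefore $h\circ f=\hat f\circ h$.
\end{proof}

\section{A family with three singular values}\label{sec:family}

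From now on
$$r=\tfrac1{20},\qquad\delta=10^{-6},\qquad c_k=(-1)^k,\qquad\Delta=\{(\lambda_{-1},\lambda_0,\lambda_1):|\lambda_s-s|<100\delta\}.$$

\subsection{Description of the family}

\begin{defi}
A \emph{spiral} of center $w$ and size $\varrho$ is a pair of Jordan domains
$$\Sigma\Subset\Sigma^+\subset\{2\varrho<|z-w|<4\varrho\}$$
such that $\partial\Sigma$ is analytic and $\Sigma$ meets every half-line issued from $w$. Its \emph{core} is $U=D(w,\varrho)$. We fix a lowest point of $\overline\Sigma$ and a point of $\overline\Sigma$ closest to $w$. They are distinct, and we fix a Riemann map $\chi:\overline\D\to\overline\Sigma$ sending $\pm1$ to them.
\end{defi}

The function $\arg(z-w)$ has a continuous branch on $\overline\Sigma$. For given $w$ and $\varrho$, its oscillation can be made as large as we wish.

The point of the next proposition is that its bounds are uniform. An \emph{absolute} constant, or modulus of continuity, depends neither on $\lambda$ nor on the choices made in the statement.

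\begin{prop}\label{prop:family}
There exist integers $2\le x_1<x_2<\cdots$, points $w_k$ and numbers $\bar\varrho_k>0$ with the following property. For each $k\ge1$ choose a spiral $\Sigma_k$ of center $w_k$ and size $\varrho_k\le\bar\varrho_k$, and an integer $m_k$ above a threshold which depends only on $k$ and on this spiral. Put
$$x_0=\tfrac12,\qquad V_k=D(x_k,r),\qquad\Omega_k=D(0,r^{1/m_k}).$$
Then there is a natural family $f_\lambda=\psi_\lambda\circ g\circ\phi_\lambda^{-1}$ over $\Delta$, with $\psi_\lambda,\phi_\lambda$ quasiconformal, with critical values $\lambda_s=\psi_\lambda(s)$ for $s\in\{-1,0,1\}$ and no finite asymptotic value, such that:
\begin{itemize}
\item[$i)$] $\phi_\lambda(z)$ is holomorphic in $\lambda$, $|\phi_\lambda(z)-z|\le\delta/10$, and $\phi_\lambda(z)-z\to0$ as $z\to\infty$. The maps $\phi_\lambda^{\pm1}$ have an absolute modulus of continuity. There are points $o_\pm\in D(\pm1,\delta/10)$ with $g(o_\pm)=0$.
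\item[$ii)$] The family is $(\delta,r)$-contracting.
\item[$iii)$] There are inverse branches of $f_\lambda$
$$a_s:V_0\to D(s,\delta),\quad q:V_0\to D(x_0,\delta),\quad p_k:V_k\to D(x_{k-1},\delta),\quad e_k:V_0\to\phi_\lambda(U_k),$$
and univalent maps $u_k:D(0,\sqrt r)\to\phi_\lambda(U_k)$ and $d_k:\Omega_k\to\phi_\lambda(\Sigma_k)$ with
$$f_\lambda(u_k(\zeta))=\lambda_{c_k}+\zeta^2,\qquad f_\lambda(d_k(\zeta))=\lambda_0+\zeta^{m_k}.$$
All of them depend holomorphically on $\lambda$. The set $\phi_\lambda(D(w_k,4\varrho_k))$ lies in $D(x_k,\delta)$ and misses the image of $p_{k+1}$. The distance between the images of $q$ and $p_1$ has a positive absolute lower bound.
\item[$iv)$] $d_k(\zeta)=\phi_\lambda\circ\chi_k\big(\zeta\,e^{G(\zeta^{m_k})/m_k}\big)$, where $G$ is a fixed holomorphic function on $D(0,2r)$. In particular $d_k$ has a modulus of continuity depending only on the $k$-th spiral.
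\item[$v)$] The inverses of the maps in $iii)$ have moduli of continuity which are absolute for $a_s$ and $q$. They depend only on $k$ for $p_k$, only on $\varrho_k$ for $e_k$ and $u_k$, and only on the $k$-th spiral and $m_k$ for $d_k$.
\item[$vi)$] Except at the points $d_k(0)$, the local degree of $f_\lambda$ has an absolute bound.
\end{itemize}
\end{prop}

\subsection{Quasiconformal folding}

Let $\T$ be an unbounded, connected, locally finite plane graph whose vertices are labelled $\pm1$, with opposite labels at adjacent vertices. It has \emph{bounded geometry} with constant $M$ if:
\begin{itemize}
\item its edges, rescaled to unit diameter, are $C^2$ with bounds $M$;
\item adjacent edges meet at angles at least $1/M$, and the ratio of their diameters is at most $M$;
\item $\diam e\le M\dist(e,e')$ for non-adjacent edges $e,e'$.
\end{itemize}
Let $\T(\kappa)$ be the union over all edges of the sets $\{z:\dist(z,e)<\kappa\diam e\}$.

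\begin{thm}[Bishop]\label{thm:fold}
Let $\T$ have bounded geometry with constant $M$. Assume that its bounded faces are Jordan domains with disjoint closures, and that a conformal map $\tau$ is given on each face as follows.
\begin{itemize}
\item A bounded face with $2m$ vertices is mapped onto $\D$. Its vertices go to the $2m$-th roots of unity, and $\tau^m$ agrees with their labels.
\item An unbounded face is mapped onto the right half-plane, with $\infty$ fixed. Each side of each edge goes to an interval of length at least $2\pi$.
\end{itemize}
Then there are $\kappa$ and $K$, depending only on $M$, and a $K$-quasiregular map $g_0:\C\to\C$ which, outside $\T(\kappa)$, equals $\tau^m$ in the bounded faces and $e^\tau$ in the unbounded ones. It has no finite asymptotic value. Apart from the centers $\tau^{-1}(0)$ of the bounded faces, its critical points have value $\pm1$ and local degree at most $K$.
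\end{thm}

This is \cite[Theorem 7.2]{Bis15}. The dependence of the constants and the position of the critical points are spelled out in \cite[Section 3]{BL19}. The critical points over $\pm1$ are vertices of the folded graph, whose valence is bounded in terms of $M$; see also \cite[Section 3]{Bis17}.

\subsection{Proof of Proposition \ref{prop:family}}

We will fix, in this order, a large integer $n_0$, a large odd integer $n_1$ and a small $\eps>0$. None of them depends on the spirals or on the $m_k$.

\medskip
$a)$ \emph{The graph.}
Let $\sigma(z)=\eps(1+|z|)^{-3}$. For $x\in\frac12\Z$ let $D_x^\pm=D(x\pm4i\sigma(x),\sigma(x))$. The integers $x_k$ are specified in step $c)$. We let $w_k$ be the center of $D^+_{x_k}$ and $\bar\varrho_k=\sigma(x_k)/4$.

Start from the \emph{comb} $\R\cup\{\re z\in\frac14+\Z\}$. For $x\in\{-1,0,\frac12,1\}$, add $\partial D_x^+$ and the vertical segment joining it to $x$. For $k\ge1$, add $\partial U_k$, $\partial\Sigma_k$, the vertical segment from the lowest point of $\overline{\Sigma_k}$ to $\R$, and the radial segment from its closest point to $\partial U_k$. All junctions are orthogonal. On the round faces let $\tau$ be a similarity sending the junction to $1$, and let $m=n_0$. On $\Sigma_k$ let $\tau=\chi_k^{-1}$ and $m=m_k$. This determines the vertices of the bounded faces, and the junctions are among them.

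For $y$ on the boundary of a bounded face put $l(y)=\pi/(m|\tau'(y)|)$, which is comparable to the length of the edge at $y$. Define
$$t(z)=\min\Big\{\frac{\sigma(z)}{n_0},\ \inf_y\Big(l(y)+\frac{|z-y|}{n_0}\Big)\Big\}.$$
This function is $1/n_0$-Lipschitz. It is comparable to $\sigma/n_0$ on the comb and to $l$ on the circles. It equals $l$ on $\partial\Sigma_k$ once $m_k$ is large. Cut the rectilinear parts of the graph into edges of length comparable to $t$. The only cycles are the boundaries of the bounded faces, so the parity of the number of edges on each added segment can be chosen to make the labels consistent.

For $n_0$ and the $m_k$ large, $t$ is almost constant in each disk $D(z,100\,t(z))$ with $z\in\T$. In that disk the graph is, after rescaling, $C^2$-close to a line, possibly met at a right angle by a line or a half-line. So $\T$ has bounded geometry with an absolute constant, independent of $n_0$ and $\eps$. The same then holds for $\kappa$ and $K$.

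Fix $n_0$ much larger than $\kappa$. Then $\dist(z,\T)\le C\kappa\,t(z)$ on $\T(\kappa)$. Consequently $\T(\kappa)$ misses the disks $D_x^-$. In a bounded face its points satisfy $1-|\tau|\le C\kappa/m$, provided again that the $m_k$ are large. So there is an absolute $a\in(0,\frac12)$ such that $\T(\kappa)$ misses $\{|\tau|^m<a\}$ in every bounded face. Finally, the union of $\T(\kappa)$ and of the bounded faces lies within $O(\eps)$ of the comb and has area $O(\eps)$, because $\sigma$ is integrable along the comb.

\medskip
$b)$ \emph{A Chebyshev polynomial.}
Let $P(w)=\sin(n_1\arcsin w)$. Its critical values are $\pm1$, it preserves $\{-1,1\}$, and it fixes $0$. The components of the preimage under $P$ of any disk of radius $3r$ have diameter $O(1/n_1)$, and $P(w/n_1)\to\sin w$. We may therefore fix $n_1$ so that these diameters are less than $a/100$, and so that for $x=-1,0,\frac12,1$ the set $P^{-1}(D(x,2r))$ has a component in $D(0,a)$, of degree $2,1,1,2$ respectively, with only the second one containing $0$. We put $G(w)=\log(P^{-1}(w)/w)$, using the branch of $P^{-1}$ which fixes $0$.

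\medskip
$c)$ \emph{The unbounded faces.}
Each of them is a vertical half-strip outside a compact set, so its conformal map $\tau$ grows exponentially, while the edges shrink polynomially. Multiplying each $\tau$ by a large constant, we can ensure that:
\begin{itemize}
\item the sides of the edges have $\tau$-length at least $2\pi$;
\item the sets $\{\re\tau\le1\}$ have total area at most $\eps$;
\item $e^\tau$ takes some value more than $K$ times on each disk of radius $\sqrt\eps/100$ whose double lies in the face;
\item for each $x\in\frac12\Z$ there is an integer $x'\ge|x|+2$ such that $P\circ e^\tau$ has an inverse branch from $D(x',2r)$ into $D_x^-$.
\end{itemize}
The faces in the lower half-plane are fixed half-strips, with edges of length comparable to $\sigma/n_0$. We can therefore choose $\tau$ on them first, once and for all. We then define $x_{k+1}=(x_k)'$, starting from $x_0=\frac12$.

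Let $g_0$ be given by Theorem \ref{thm:fold} and let $g=P\circ g_0$. Its critical values are $-1,0,1$, it has no finite asymptotic value, and its local degrees are as in $vi)$.

\medskip
$d)$ \emph{Preimages are small.}
We claim that the components of the preimage under $g$ of a disk of radius $3r$ have diameter $O(\sqrt\eps)$. By $b)$, the image under $g_0$ of such a component lies in a disk $O$ whose double $2O$ has radius less than $a$, and either contains none of $-1,0,1$ or is centered at one of them.

Let $Y$ be a component of $g_0^{-1}(2O)$. If $Y$ contains the center of a bounded face, it lies in that face and we are done. Otherwise $g_0:Y\to2O$ is, up to a similarity, the $j$-th power of a $K$-quasiconformal homeomorphism onto $\D$, with $j\le K$. By quasiconformal distortion, $Y\cap g_0^{-1}(O)$ contains a round disk whose radius is comparable to the diameter of this set. On that disk $g_0$ is at most $K$-to-one. Its radius is therefore less than $\sqrt\eps$: any disk of radius $\sqrt\eps$ contains a disk of radius $\sqrt\eps/100$ whose double misses $\T(\kappa)$ and the bounded faces. This proves the claim.

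\medskip
$e)$ \emph{The family.}
Fix a smooth function $b$ with values in $[0,1]$, equal to $1$ on $D(0,3r)$, supported in $D(0,4r)$, and with $|\nabla b|\le2/r$. Let
$$\psi_\lambda(w)=w+\sum_s(\lambda_s-s)\,b(w-s).$$
The Beltrami coefficient $\mu_\lambda$ of $\psi_\lambda\circ g$ is holomorphic in $\lambda$, and its norm has an absolute bound less than $1$. It vanishes outside $\T(\kappa)$, the bounded faces and $\{\re\tau\le1\}$, hence outside a set of area $O(\eps)$.

Let $\mathcal S$ be the Beurling transform. For suitable exponents $p<2<p'$, the series $\mu_\lambda+\mu_\lambda\mathcal S\mu_\lambda+\cdots$ converges in $L^p\cap L^{p'}$, and its norm tends to $0$ with $\eps$. Its Cauchy transform is then uniformly small and tends to $0$ at infinity. Adding the identity, we obtain a quasiconformal homeomorphism $\phi_\lambda$ with coefficient $\mu_\lambda$, holomorphic in $\lambda$ (see \cite[Chapter 5]{AIM09}). The map $f_\lambda=\psi_\lambda\circ g\circ\phi_\lambda^{-1}$ is entire.

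Fix $\eps$ so small that $|\phi_\lambda-\id|$, the diameters in $d)$, and $5\eps$ are all less than $\delta/10$. Uniformly quasiconformal maps at bounded distance from the identity are uniformly equicontinuous. This gives $i)$, with $o_\pm$ the centers of $D^+_{\pm1}$. Item $ii)$ follows from $d)$.

We take $a_s$, $q$, $e_k$ and $u_k$ by pulling back the components found in $b)$ through a branch of $\tau^{n_0}$, in $D_s^+$, $D^+_{1/2}$ and $U_k$, and composing with $\phi_\lambda$. We take $p_k$ in the same way from the branch into $D^-_{x_{k-1}}$ found in $c)$, and we define $d_k$ by the formula in $iv)$. Before composition with $\phi_\lambda$, these maps do not depend on $\lambda$, extend univalently to larger disks, and take values where $\mu_\lambda=0$. Items $iii)$, $iv)$ and $v)$ follow. \qed

\section{The continuum of parameters}\label{sec:continuum}

Besides the spirals and the degrees $m_k$, the construction involves integers $W_k\ge10$ and $N_k\ge1$. All of these are arbitrary until Section \ref{sec:choice}.

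\begin{defi}
The \emph{marks} are the points $-1,0,1,x_0,x_1,\dots$. The \emph{stations} are the disks $D(\lambda_s,r)$ and $V_k$. The \emph{cells} are the images of the maps $a_s,q,p_k,e_k,u_k,d_k$, and we name each cell after its map.
\end{defi}

Each cell lies within $\delta$ of a mark and is a component of the preimage of a station. Distinct cells are disjoint. The \emph{degree} of a cell is the degree of $f_\lambda$ on it: $2$ for $u_k$, $m_k$ for $d_k$, and $1$ otherwise.

\subsection{Prescribing the singular orbits}

Consider independent variables $\lambda\in\Delta$, $\zeta_k\in\Omega_k$ for $k\ge1$, and $y_k\in V'=D(x_0,r/4)$ for $k\ge0$. Write
$$z_k=d_k(\zeta_k),\qquad b_k=q(y_k),\qquad v_k=p_1\circ\cdots\circ p_k:V_k\to V_0 .$$
We define univalent maps
$$\Gamma_k:V_k\to a_{c_k}(V_0),\quad\Theta_k:V_0\to a_0(V_0),\quad R_k:\phi_\lambda(U_k)\to\phi_\lambda(U_k),\quad T_k:V_{k+2}\to V_k$$
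by $\Gamma_1=a_{-1}\circ v_1$, $\Gamma_2=a_1\circ v_2$, $\Theta_0=a_0$, and for $k\ge1$
\begin{align*}
R_{k+1}(x)&=u_{k+1}\Big(\big(\Gamma_{k+1}(x)-\Gamma_{k+1}(z_{k+1})\big)^{1/2}\Big),\\
\Theta_k&=\Theta_{k-1}\circ q^{W_k}\circ v_{k+1}\circ R_{k+1}^{N_k}\circ e_{k+1},\\
T_k(x)&=d_k\Big(\big(\Theta_k(v_{k+2}(x))-\Theta_k(b_k)\big)^{1/m_k}\Big),\\
\Gamma_{k+2}&=\Gamma_k\circ T_k .
\end{align*}
Here $q^W$ and $R^N$ are iterates. The quantities under the roots have modulus less than $2\delta$. They do not vanish, because $z_{k+1}\notin\phi_\lambda(U_{k+1})$ and because the cells $p_1$ and $q$ are disjoint. Their domains are simply connected, so we can fix holomorphic branches of the roots once and for all.

The maps $\Gamma_{k+1}$ and $\Theta_{k-1}$ depend only on the variables $\lambda$, $\zeta_1,\dots,\zeta_k$ and $y_0,\dots,y_{k-1}$. Since $q$ and $\Theta_{k-1}$ map $V_0$ into disks of radius $\delta$, Cauchy's estimates give
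\begin{equation}\label{eq:small}
\diam\Theta_{k-1}(q^{W_k}(V_0))\le2^{-W_k}.
\end{equation}

For $n\ge1$ consider the system
\begin{equation}\label{eq:system}
\begin{gathered}
\lambda_{-1}=\Gamma_1(z_1),\qquad\lambda_1=\Gamma_2(z_2),\qquad\lambda_0=\Theta_0(b_0),\\
\zeta_k=d_k^{-1}\circ T_k(z_{k+2}),\qquad y_{k-1}=q^{W_k-1}\circ v_{k+1}\circ R_{k+1}^{N_k}\circ e_{k+1}(b_k)\qquad(1\le k\le n).
\end{gathered}
\end{equation}
Let $X_n$ be the set of those $\lambda$ which occur in a solution.

\begin{lem}\label{lem:Xn}
The set $X_n$ is open, the variables in \eqref{eq:system} are holomorphic functions of $\lambda\in X_n$, and
$$(\zeta_{n+1},\zeta_{n+2},y_n):X_n\to\Omega_{n+1}\times\Omega_{n+2}\times V'$$
is biholomorphic. The points $z_k$ and $y_k$ are iterates of $\lambda_{c_k}$ and $\lambda_0$ respectively, at times independent of $\lambda$. The intersection $X=\bigcap X_n$ is a continuum.
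\end{lem}

\begin{proof}
Fix $(\zeta_{n+1},\zeta_{n+2},y_n)$. The right-hand sides of \eqref{eq:system} map the polydisk of the remaining variables holomorphically into a compact subset of itself. By \cite{EH70} there is a unique fixed point. It is the limit of the iterates, so it is holomorphic in $(\zeta_{n+1},\zeta_{n+2},y_n)$.

At a solution we have $\lambda_{c_k}=\Gamma_k(z_k)$ for $k\le n+2$, and $\lambda_0=\Theta_k(b_k)$ for $k\le n$. Hence for $k\le n$
\begin{equation}\label{eq:branches}
f_\lambda\circ R_{k+1}=\Gamma_{k+1},\qquad f_\lambda\circ T_k=\Theta_k\circ v_{k+2}.
\end{equation}
By induction, the maps involved are inverse branches of iterates of $f_\lambda$. So $z_k$ and $y_k=f_\lambda(b_k)$ are iterates of singular values, and $\lambda$ determines the solution. The map $(\zeta_{n+1},\zeta_{n+2},y_n)\mapsto\lambda$ is thus holomorphic and injective, hence biholomorphic onto an open set.

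Clearly $X_{n+1}\subset X_n$. On $X_{n+2}$ the coordinates $\zeta_{n+1},\zeta_{n+2},y_n$ stay in compact subsets of their disks, so $X_{n+2}\Subset X_n$. Thus $X$ is a decreasing intersection of continua.
\end{proof}

By \eqref{eq:small} and \eqref{eq:system}, on $X_n$ we have
\begin{equation}\label{eq:core}
|\lambda_s-s|<\delta,\qquad0<|\zeta_k|^{m_k}\le2^{-W_k},\qquad|y_{k-1}-x_0|<\delta\qquad(1\le k\le n).
\end{equation}

Let $\lambda\in X$. Each of our maps is an inverse branch of some iterate $f_\lambda^\nu$, and its image travels through a sequence of $\nu$ cells, which we call its \emph{word}. Composition concatenates words. By \eqref{eq:branches}, the word of $R_{k+1}$ is $u_{k+1}$ followed by that of $\Gamma_{k+1}$, and the word of $T_k$ is $d_k$ followed by that of $\Theta_k\circ v_{k+2}$. An induction gives:
\begin{itemize}
\item[(W)] The words of $\Gamma_{k+1}$ and $\Theta_{k-1}$ are determined by $(W_j,N_j)_{j<k}$. They contain $d_j$ only for $j<k$, $e_j$ and $u_j$ only for $j\le k$, and $p_j$ only for $j\le k+1$.
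\end{itemize}

\begin{lem}\label{lem:disjoint}
For $\lambda\in X$, the three singular orbits lie in the union of the cells. They are unbounded and pairwise disjoint.
\end{lem}

\begin{proof}
The orbits follow the words of the maps $\Gamma_k$ and $\Theta_k$, so they lie in cells and are unbounded. For $k\ge2$, consider which of the cells $e_k,u_k,d_k$ is visited first. By (W), it is $d_k$ for the orbit of $\lambda_{c_k}$, and $u_k$ for the other two orbits. Two orbits which meet would give the same answer for all large $k$. Taking $k$ of both parities, we see that no two orbits meet.
\end{proof}

\subsection{Three estimates}

Let $\omega(\lambda)$ be the fixed point of $q$ and let $L(\lambda)=-\log q'(\omega(\lambda))$. These functions are holomorphic on $\Delta$, and $\re L\ge1$. For a complex function $F$ on a connected set write
$$\|F\|=\sup|\re F|+\osc\im F .$$
By Proposition \ref{prop:family} $v)$ and Lemma \ref{lem:dist}, $\|L\|\le C_0$ on $X_1$ for an absolute constant $C_0$. Using a continuous branch of the argument on $\Sigma_k$, put
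$$\vartheta_k=\arg\big(\phi_\lambda^{-1}(z_k)-w_k\big).$$
This measures the position of $z_k$ along its spiral. Finally let $B_k=m_k/W_k$.

\begin{lem}[Turning]\label{lem:turn}
On $X_n$, for $n\ge k$,
$$m_k\log\zeta_k=-W_kL-\tfrac i2N_k\vartheta_{k+1}+N_k\eta_k\qquad\text{with}\quad\|\eta_k\|\le C_k .$$
The constant $C_k$ depends only on the first $k$ spirals, on $(W_j,N_j,m_j)_{j<k}$, on $B_k$ and on $\varrho_{k+1}$.
\end{lem}

It is essential that $C_k$ depends neither on the shape of $\Sigma_{k+1}$ nor on $N_k$.

\begin{proof}
Call a bound \emph{admissible} if it has the dependence stated for $C_k$. Write $O(1)$ for a continuous function on $X_n$ with an admissible bound on $\|\cdot\|$. We have
$$\zeta_k^{m_k}=\Theta_k(v_{k+2}(z_{k+2}))-\Theta_k(b_k).$$
This is the product of $v_{k+2}(z_{k+2})-b_k$ and of the difference quotients of the successive factors of $\Theta_k$. We estimate the logarithm of each term.

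\smallskip
\emph{The initial difference.} It has the form $p_1(x)-q(y_k)$ with $x\in D(x_1,\delta)$. The modulus of the holomorphic function $p_1(x)-q(y)$ on $\Delta\times V_1\times V_0$ lies between two positive absolute constants. By Lemma \ref{lem:dist} $c)$, the logarithm of this term is $O(1)$.

\smallskip
\emph{The maps $F=e_{k+1}$, $v_{k+1}$, $u_{k+1}$, $\Theta_{k-1}$, $\Gamma_{k+1}$.} For all values of the variables, $F^{-1}$ has an admissible modulus of continuity. This follows by induction from Proposition \ref{prop:family} $v)$ and the formulas
$$R_j^{-1}=\Gamma_j^{-1}\big(\Gamma_j(z_j)+(u_j^{-1})^2\big),\qquad T_j^{-1}=(\Theta_j\circ v_{j+2})^{-1}\big(\Theta_j(b_j)+(d_j^{-1})^{m_j}\big),$$
in which the exponents $2$ and $m_j$ denote powers. Only $R_j$ with $j\le k$ and $T_j$ with $j<k$ occur. By Koebe's theorem, $\log|[F]|$ has an admissible bound when both points lie in the concentric disk of half the radius.

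By \eqref{eq:core}, each of the variables $\lambda,\zeta_1,\dots,\zeta_k,y_0,\dots,y_{k-1}$ ranges over a set of admissible hyperbolic diameter. For $\zeta_k$ this is because
$$|\zeta_k|\,r^{-1/m_k}\le(2^{-W_k}/r)^{1/m_k}\le2^{-1/(2B_k)}.$$
Lemma \ref{lem:dist} $c)$ now gives $\log[F]=O(1)$ when both points lie in the concentric disk of a quarter of the radius. This is the case wherever we use it.

\smallskip
\emph{The factor $q^{W_k}$.} Under iteration of $q$ both points tend to $\omega$ at an absolute geometric rate. By Koebe's theorem the errors are summable, and $\log[q^{W_k}]=-W_kL+O(1)$.

\smallskip
\emph{The factors $R=R_{k+1}$.} Each is evaluated at two points $x,x'$ which both lie in $e_{k+1}(D(x_0,\delta))$ or both lie in $u_{k+1}(D(0,\sqrt{2\delta}))$. They are at bounded hyperbolic distance in $\phi_\lambda(U_{k+1})$, so $\log[R](x,x')=\log R'(x)+O(1)$. Moreover
$$R'(x)=\frac{u_{k+1}'(\xi)\,\Gamma_{k+1}'(x)}{2\xi},\qquad\xi^2=[\Gamma_{k+1}](x,z_{k+1})\,(x-z_{k+1}).$$
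Therefore $\log[R](x,x')=-\frac12\log(z_{k+1}-x)+O(1)$.

Now consider the function $(\phi_\lambda(z)-\phi_\lambda(z'))/(z-w_{k+1})$, for
$$|\lambda_s-s|\le\delta,\qquad2\varrho_{k+1}\le|z-w_{k+1}|\le4\varrho_{k+1},\qquad z'\in U_{k+1}.$$
By Proposition \ref{prop:family} $i)$, its modulus of continuity and positive upper and lower bounds on its modulus depend only on $\varrho_{k+1}$. It has a continuous logarithm, since $\phi_\lambda$ preserves orientation. This logarithm therefore has admissible oscillation. It follows that $\log(z_{k+1}-x)=i\vartheta_{k+1}+O(1)$.

Each of the $N_k$ factors $R$ thus contributes $-\frac i2\vartheta_{k+1}+O(1)$. Summing gives the lemma.
\end{proof}

For the other two estimates, fix $\lambda\in X$ and write $f=f_\lambda$. By contraction, the iterated preimage components of a simply connected domain of diameter at most $2r$ have diameter at most $\delta$. Each of these domains contains at most one singular value, so they are simply connected and $f$ maps each properly onto the next.

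\begin{defi}
The \emph{$k$-late} cells are the cells $d_j$ with $j\ge k$ and the cells $e_j,u_j$ with $j>k$. A continuum is \emph{tame} if it and each of its forward images lies in a cell.
\end{defi}

\begin{lem}[Degree]\label{lem:degree}
There is $M_k$, depending only on $(W_j,N_j,m_j)_{j<k}$, with the following property. Let $Y'$ be a station and $Y$ a component of $f^{-J}(Y')$. If $Y,f(Y),\dots,f^{J-1}(Y)$ lie in cells which are not $k$-late, then $f^J:Y\to Y'$ has degree at most $M_k$.
\end{lem}

\begin{proof}
The three singular orbits enter a $k$-late cell right after following the words of $\Gamma_k$, $\Gamma_{k+1}$ and $\Theta_{k-1}\circ q^{W_k}\circ v_{k+1}$ respectively. The cells $q$ and $p_j$ have degree $1$. So by (W), the product of the degrees of the cells in each of these words has a bound $M$ depending only on $(W_j,N_j,m_j)_{j<k}$.

If no $f^i(Y)$ with $1\le i\le J$ contains a singular value, the degree is $1$. Otherwise take the least such $i$. Then $f^{i-1}$ is injective on $Y$, and the next step has degree at most $\max(2,m_1,\dots,m_{k-1})$. The remaining cells form an initial part of one of the three words, so they contribute at most $M$.
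\end{proof}

\begin{lem}[Tame continua]\label{lem:tame}
If $E$ is a tame continuum in the cell $d_k$, then
$$\diam d_k^{-1}(E)\le\max\big(C_k'/m_k,\ 2^{1-W_{k+1}/m_k}\big).$$
The constant $C_k'$ depends only on the first $k+1$ spirals and on $(W_j,N_j,m_j)_{j<k}$.
\end{lem}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of the data listed for $C'_k$. We will use the following observation:
\begin{itemize}
\item[$(\dagger)$] in a cell of degree at most $2$, the points whose image lies in a cell form a set of hyperbolic diameter at most $1$.
\end{itemize}

Write $\Theta_k\circ q^{W_{k+1}}=F_1\circ\cdots\circ F_n$, where $F_1=\Theta_{k-1}$ and every other $F_i$ is one of $q$, $v_{k+1}$, $R_{k+1}$, $e_{k+1}$. Put $\Xi_i=F_1\circ\cdots\circ F_i$ and $\Xi_0=\id$. Let $\beta_i=\Xi_i^{-1}(\lambda_0)$, a point of the orbit of $\lambda_0$, and let $Q_i$ be the cell containing it. Each $Q_i$ has degree at most $2$, and $F_i$ maps $Q_i$ univalently into $Q_{i-1}$.

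The continuum $f(E)$ lies in $Q_0=a_0(V_0)$, the only cell of its station. Let $i$ be the largest index with $f(E)\subset\Xi_i(Q_i)$. If $i=n$, then $|\zeta|^{m_k}\le2^{-W_{k+1}}$ on $d_k^{-1}(E)$ by \eqref{eq:small}, and we are done. Otherwise, $E'=\Xi_i^{-1}(f(E))$ is a tame continuum in $Q_i$ which is not contained in $F_{i+1}(Q_{i+1})$.

We claim that $E'$ has bounded hyperbolic diameter in some simply connected domain $Y$ which omits $\beta_i$. Let $\nu$ be the length of the word of $F_{i+1}$. We choose a time $j\le\nu$ and a domain $Y'\supset f^j(E')$, and let $Y$ be the component of $f^{-j}(Y')$ containing $E'$.
\begin{itemize}
\item Suppose that $E'$ and $\beta_i$ visit the same cells at all times up to $\nu$. Take $j=\nu$ and $Y'=Q_{i+1}$. Then $Y$ and $F_{i+1}(Q_{i+1})$ are distinct components of $f^{-\nu}(Y')$, so $\beta_i\notin Y$.
\item Otherwise, let $j$ be the first time at which the two cells differ. They lie in the same station, which by (W) is not a $V_l$ with $l>k+1$. Let $Y'$ be the cell containing $f^j(E')$, unless this cell is some $d_l$; in that case $l\le k+1$ and we take $Y'=\phi_\lambda(\Sigma_l^+)$. The domain $Y'$ meets no other cell, so $f^j(\beta_i)\notin Y'$ and $\beta_i\notin Y$.
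\end{itemize}
In both cases $\diam_{Y'}f^j(E')$ is bounded, either by $(\dagger)$ or because $\Sigma_l\Subset\Sigma_l^+$ and $\phi_\lambda^{\pm1}$ have an absolute modulus of continuity. The domains $Y,\dots,f^{j-1}(Y)$ lie in the first $j$ cells of the word of $F_{i+1}$, so by (W) the degree of $f^j:Y\to Y'$ is bounded. The claim follows from Lemma \ref{lem:dist} $d)$.

By Lemma \ref{lem:dist} $b)$, a continuous branch of $\log(z-\beta_i)$ maps $E'$ onto a set of bounded diameter. So does a branch of $\log[\Xi_i](\beta_i,z)$, by $(\dagger)$ and Lemma \ref{lem:dist} $a)$. Their sum is a branch of $\log(\Xi_i(z)-\lambda_0)$. Since $E$ is connected, it follows that a branch of $m_k\log\zeta$ maps $d_k^{-1}(E)$ onto a set of bounded diameter. As $|\zeta|<1$, this gives $\diam d_k^{-1}(E)\le C_k'/m_k$.
\end{proof}

\subsection{Choice of the constants}\label{sec:choice}

Choose any first spiral, and let $B_1=1$. Suppose that the first $k$ spirals, the integers $B_1,\dots,B_k$ and $(W_j,N_j,m_j)_{j<k}$ have been chosen. We make the following choices, in this order.
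\begin{enumerate}
\item The number $M_k$ is known. Choose $\eps_k>0$, less than $\eps_{k-1}$ if $k>1$, with $\Phi_{M_k}(100\eps_k)\le1/k$. Choose $\varrho_{k+1}\le\bar\varrho_{k+1}$ so small that $\phi_\lambda(D(w_{k+1},4\varrho_{k+1}))$ has diameter at most $\eps_k$. This is possible because the modulus of continuity of $\phi_\lambda$ is absolute.
\item Now $C_k$ is known. Choose an integer $A_k\ge kC_k$, and put
$$\ell_{k+1}=2A_k(2\pi B_k+C_0+2).$$
\item Choose the spiral $\Sigma_{k+1}$ and two angles $\alpha_{k+1}^\pm$ so that the values of $\arg(\chi_{k+1}-w_{k+1})$ at the points $e^{i\alpha^\pm_{k+1}}$ differ by more than $\ell_{k+1}$. Choose an integer $B_{k+1}$ so large that this remains true at any points $e^{\xi^\pm}\in\overline\D$ with
$$|\xi^\pm-i\alpha_{k+1}^\pm|\le(C_0+2)/B_{k+1}.$$
\item Now $C_k'$ is known. Put $W_k=A_kN_k$ and $m_k=B_kW_k$, where $N_k$ is so large that:
\begin{itemize}
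\item $W_k\ge\max(10,k,\sup_{D(0,r)}|G|)$;
\item $m_k$ exceeds the previous $m_j$, the threshold of Proposition \ref{prop:family}, and the bound in its item $vi)$;
\item $d_k$ maps sets of diameter at most $C_k'/m_k$ to sets of diameter at most $\eps_k$;
\item if $k>1$, $d_{k-1}$ maps sets of diameter at most $2^{1-W_k/m_{k-1}}$ to sets of diameter at most $\eps_{k-1}$.
\end{itemize}
The last two conditions can be met by Proposition \ref{prop:family} $iv)$.
\end{enumerate}
Every constant used at a given step is independent of the later choices. Once all choices are made, Proposition \ref{prop:family} and Lemma \ref{lem:Xn} provide the family $(f_\lambda)$ and the continuum $X$. By (1), (4) and Lemma \ref{lem:tame}, for $\lambda\in X$:
\begin{equation}\label{eq:late}
\text{every tame continuum in a $k$-late cell has diameter at most }\eps_k .
\end{equation}

\subsection{Properties of the continuum}

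\begin{prop}\label{prop:nontrivial}
The continuum $X$ is nontrivial.
\end{prop}

\begin{proof}
Fix $n$. We show by descending induction on $k\le n$ that, on $X_n$,
$$\osc\vartheta_{k+1}\ge\ell_{k+1}\qquad\text{and}\qquad\osc\arg\zeta_k>2\pi .$$

The coordinate $\zeta_{n+1}$ takes every value in $\Omega_{n+1}$, in particular the values $\exp(-1/B_{n+1}+i\alpha_{n+1}^\pm)$. The correction $G/m_{n+1}$ in Proposition \ref{prop:family} $iv)$ is at most $1/B_{n+1}$. So choice (3) gives the first inequality for $k=n$.

If the first inequality holds for $k$, Lemma \ref{lem:turn} gives the second one:
$$m_k\osc\arg\zeta_k\ge\tfrac12N_k\ell_{k+1}-C_0W_k-C_kN_k\ge(2\pi B_k+1)W_k>2\pi m_k .$$
The same lemma gives $\big|\log|\zeta_k|\big|\le(C_0+1)/B_k$. Since $X_n$ is connected, $\arg\zeta_k$ takes every value modulo $2\pi$. If $k\ge2$, it takes the values $\alpha_k^\pm$, and choice (3) gives $\osc\vartheta_k\ge\ell_k$. This completes the induction.

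The continuous function $\arg\zeta_1$ thus has oscillation at least $2\pi$ on every $X_n$. By compactness the same holds on $X$.
\end{proof}

\begin{prop}\label{prop:nodisk}
Every holomorphic map $\D\to\Delta$ with values in $X$ is constant.
\end{prop}

\begin{proof}
Let $t\mapsto\lambda(t)$ be such a map, and fix a point of $\D$. By the \emph{speed} of a holomorphic function of $t$ in a product of hyperbolic domains we mean the largest hyperbolic norm of the derivatives of its coordinates at this point. Holomorphic maps between polydisks or half-planes do not increase speeds. Let $v$ be the speed of $\lambda$ in $\Delta$. The set $X_n$ lies in the concentric polydisk which is $100$ times smaller. By Lemma \ref{lem:Xn}, $100v$ is therefore at most the speed of $(\zeta_{n+1},\zeta_{n+2},y_n)$ in $\Omega_{n+1}\times\Omega_{n+2}\times V'$.

As $n\to\infty$, $y_n$ tends to $\omega(\lambda)$ uniformly on $X$. Its speed tends to that of $\omega(\lambda)$ in $V'$, which is at most $v$.

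Next write $\zeta_k=r^{1/m_k}e^{-H_k/B_k}$, where $H_k$ takes values in the right half-plane. The speed of $\zeta_k$ is at most that of $H_k$ in this half-plane. By Lemma \ref{lem:turn} and choice (2),
$$|\re(H_k-L)|\le1/k+|\log r|/W_k\longrightarrow0 .$$
So the speed of $H_k$ tends to that of $L(\lambda)$, which is at most $v$.

Hence $100v\le v$, and $v=0$.
\end{proof}

\begin{prop}\label{prop:expansive}
For all $\lambda\in X$, the map $f=f_\lambda$ is $r$-expansive.
\end{prop}

\begin{proof}
Suppose that $E$ is a nontrivial continuum whose images $E_j=f^j(E)$ all have diameter at most $r$. By contraction they have diameter at most $\delta$.

We first show that the following is impossible:
\begin{itemize}
\item[$(\ddagger)$] for infinitely many $j$ there is a round disk $Y'_j$ of radius between $r/4$ and $r$, with $E_j\subset\frac34Y'_j$, such that $f^j$ has degree bounded independently of $j$ on the component $Y_j$ of $f^{-j}(Y_j')$ containing $E$.
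\end{itemize}
Indeed, let $j<j'$ be two such times. The set $f^j(Y_{j'})$ contains $E_j$ and has diameter at most $\delta$, so it lies in $\frac78Y_j'$. By Lemma \ref{lem:dist} $d)$, $Y_{j'}$ is a subset of $Y_j$ of uniformly bounded hyperbolic diameter. These inclusions therefore contract the hyperbolic metrics by a uniform factor. As there are infinitely many of them, $E$ would be a point.

If $E_j$ has a point at distance at least $r/2$ from all marks, the disk of radius $r/4$ around that point misses the singular orbits, so it pulls back with degree $1$. This can happen only finitely often. Hence for large $j$ there is a station $Y_j'$ with $E_j\subset\frac34Y_j'$.

Suppose that the component of $f^{-1}(Y'_{j+1})$ containing $E_j$ is not a cell. Then it meets no cell, so it misses the singular orbits. The degree of $f$ on it is bounded by Proposition \ref{prop:family} $vi)$, and all further pullbacks are univalent. This too can happen only finitely often. Replacing $E$ by a forward image, we may assume that $E$ is tame.

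Fix $k$. If no $E_j$ lay in a $k$-late cell, Lemma \ref{lem:degree} would give $(\ddagger)$. So let $J$ be the first time at which $E_J$ lies in a $k$-late cell. By \eqref{eq:late}, $E_J$ has hyperbolic diameter at most $100\eps_k$ in its station $Y'$. Let $Y$ be the component of $f^{-J}(Y')$ containing $E$. Lemmas \ref{lem:degree} and \ref{lem:dist} $d)$ give
$$\diam_YE\le\Phi_{M_k}(100\eps_k)\le1/k .$$
Since $Y$ lies in a disk of radius $r$ and $k$ is arbitrary, $E$ is a point. This is a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{lem}\label{lem:julia}
For $\lambda\in X$, the Julia set of $f_\lambda$ is $\C$.
\end{lem}

\begin{proof}
An entire function of finite type has no wandering domain and no Baker domain \cite{EL92}. An attracting basin, a parabolic basin or a Siegel disk contains a closed disk whose images all have diameter at most $r$. This is excluded by Proposition \ref{prop:expansive}.
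\end{proof}

\begin{prop}\label{prop:rigid}
For $\lambda\in X$, every Beltrami differential invariant under $f=f_\lambda$ is zero.
\end{prop}

\begin{proof}
Let $\mu$ be invariant, with $\|\mu\|_\infty\le1$. For $t\in\D$ let $\theta_t$ be the quasiconformal homeomorphism with coefficient $t\mu$ which fixes $0$ and $1$.

We first normalize. We look for affine maps $A_t$, holomorphic in $t$ near $0$ and with $A_0=\id$, such that $h_t=A_t\circ\theta_t$ satisfies
\begin{equation}\label{eq:norm}
h_t(\phi_\lambda(o_\pm))=\phi_{\lambda(t)}(o_\pm),\qquad\text{where }\lambda_s(t)=h_t(\lambda_s).
\end{equation}
Use $(A(-1),A(1))$ as coordinates on affine maps. The points $\phi_\lambda(o_\pm)$ are within $\delta$ of $\pm1$. By Cauchy's estimates, the derivative of $\lambda\mapsto\phi_\lambda(o_\pm)$ has norm at most $1/100$ on $X$. So at $t=0$ and $A=\id$, the derivative with respect to $A$ of the difference of the two sides of \eqref{eq:norm} is within $1/10$ of the identity. The implicit function theorem provides $A_t$.

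Let $\tilde h_t$ be the lift of $h_t$ given by Lemma \ref{lem:lift}. Then
$$h_t\circ f\circ h_t^{-1}=f_{\lambda(t)}\circ(\tilde h_t\circ h_t^{-1}).$$
The left-hand side is entire, so the homeomorphism $\tilde h_t\circ h_t^{-1}$ is affine. By \eqref{eq:norm} it fixes two points. Hence $h_t$ conjugates $f$ to $f_{\lambda(t)}$.

Restrict $t$ to a disk around $0$ on which $|h_t(z)-z|\le\delta$ for all $|z|\le2$. Fix $n$. The set of $t$ with $\lambda(t)\in X_n$ is open and contains $0$. For such $t$, the points $f_{\lambda(t)}(z_{n+1})$, $f_{\lambda(t)}(z_{n+2})$ and $y_n$ are iterates of singular values at fixed times. They are therefore the images under $h_t$ of the corresponding points for $\lambda$, which are within $\delta$ of $0$, $0$ and $x_0$ respectively. Thus
$$|\zeta_{n+1}|^{m_{n+1}}\le4\delta,\qquad|\zeta_{n+2}|^{m_{n+2}}\le4\delta,\qquad|y_n-x_0|\le2\delta .$$
These inequalities define a compact subset of $X_n$, so our set of $t$ is also closed. It follows that $\lambda(t)\in X$ on the whole disk.

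By Proposition \ref{prop:nodisk}, $\lambda(t)$ is constant, so $h_t$ commutes with $f$. The points of a given period form a discrete set, so by continuity in $t$ the map $h_t$ fixes every periodic point. These are dense in $\C$ by Lemma \ref{lem:julia}. Hence $h_t=\id$ and $\mu=0$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Take the family and the continuum of Section \ref{sec:choice}. The functions are transcendental since they have infinitely many critical points, and $X$ is nontrivial by Proposition \ref{prop:nontrivial}.

The hypotheses of Theorem A hold by Proposition \ref{prop:family} $ii)$, Lemma \ref{lem:disjoint} and Proposition \ref{prop:expansive}. This proves $i)$. Item $iii)$ is Lemma \ref{lem:julia} together with Proposition \ref{prop:rigid}.

Finally, let $\theta$ be a quasiconformal conjugacy from $f_\lambda$ to $f_{\lambda'}$, with $\lambda,\lambda'\in X$. Its Beltrami coefficient is invariant under $f_\lambda$, so $\theta$ is affine by Proposition \ref{prop:rigid}. Each of the two maps has exactly one critical point of local degree $m_k$. Therefore
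$$\theta\big(\phi_\lambda(\chi_k(0))\big)=\phi_{\lambda'}(\chi_k(0))\qquad\text{for all }k .$$
The points $\chi_k(0)$ tend to infinity, where $\phi_\lambda-\id$ and $\phi_{\lambda'}-\id$ tend to $0$. This forces $\theta=\id$. The two maps then have the same critical values, so $\lambda=\lambda'$. This proves $ii)$.
\end{proof}

\end{document}
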